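\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\law}{\overset{\mathcal L}{\longrightarrow}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{Intervals of constant sign and a functional limit theorem\\ for the error terms in the divisor and circle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the error terms in the divisor problem, the circle problem and the mean square of the zeta function keep their sign on subintervals of $[X,2X]$ with length of order $\sqrt X$, which is best possible. We also find the limit law of the distance to the next sign change, and we solve a problem of Tsang on intervals where the error term is small. The main tool is a large values estimate for exponential sums with frequencies $\sqrt n$.
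\end{abstract}

\section{Introduction}

In this paper we determine for how long the three classical error terms
\begin{gather*}
\Delta(x)=\sum_{n\le x}d(n)-x\log x-(2\gamma-1)x,\qquad P(x)=\sum_{0\le n\le x}r(n)-\pi x,\\
E(x)=\int_0^x|\zeta(\tfrac12+iv)|^2\,dv-x\log\frac{x}{2\pi}-(2\gamma-1)x
\end{gather*}
keep the same sign. Here $d(n)$ is the number of divisors of $n$, $r(n)$ is the number of its representations as a sum of two squares, and $\gamma$ is Euler's constant.

Each of these functions has typical size $x^{1/4}$. There is a constant $C_0$ such that, for large $x$,
\begin{equation}\label{tong}
\text{each of $\Delta$, $P$, $E$ takes both signs on } [x,x+C_0\sqrt x],
\end{equation}
see Tong \cite{tong} for $\Delta$ and \cite{iv90,hbt} for all three. Heath-Brown and Tsang \cite{hbt} showed that $[X,2X]$ contains intervals of length $\gg\sqrt X(\log X)^{-5}$ without a sign change. This leaves open whether \eqref{tong} remains true with $o(\sqrt x)$ in place of $C_0\sqrt x$. We will see that it does not. The reason is that, on the scale $\sqrt x$, the error terms converge to a process with continuous paths.

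Our arguments apply to the following class of functions. Write $e(z)=e^{2\pi iz}$ and reserve the letter $q$ for squarefree positive integers. Let $R:[1,\infty)\to\mathbb R$ be right-continuous with left limits, fix $\lambda>0$, and put
\[
F(t)=t^{-1/2}R(\lambda t^2).
\]
We suppose that there are complex numbers $c_n$ and a real number $\kappa$ with the properties below.

\smallskip\noindent
{\bf (H1)} {\it Size of the coefficients}: $c_n\ll_\ve n^\ve$ for every $\ve>0$.

\smallskip\noindent
{\bf (H2)} {\it Nondegeneracy}: for every $\ve>0$ we have $\sum_{Q<q\le2Q}|c_q|^2\ge Q^{1-\ve}$ when $Q$ is large.

\smallskip\noindent
{\bf (H3)} {\it Truncated expansion}: for large $T$ and every $t\in[T,2T]$ there is a $t'$ such that $|t'-t|\le T^{-1/2}$ and $F(t)=\Sigma_T(t')+O(T^{-1/250})$, where
\[
\Sigma_T(t)=\re\sum_{n\le T^{81/80}}\frac{c_n}{n^{3/4}}\,e\Big(t\sqrt n+\frac{\kappa n^{3/2}}t\Big).
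\]

These hypotheses hold in the following cases.

\smallskip\noindent
(i) {\it The divisor and circle problems}. For $R=\Delta$ take $\lambda=1/4$ and $c_n=e(-1/8)d(n)/(2\pi)$. For $R=P$ take $\lambda=1$ and $c_n=-e(1/8)r(n)/\pi$. The Vorono\"\i\ series cut at $N\ll x$ represents $R(x)$ with error $O(x^{1/2+\ve}N^{-1/2})$, see \cite[Chapters 3 and 13]{ivbook}. This gives {\bf (H3)} with $\kappa=0$ and $t'=t$. The primes congruent to $1$ modulo $4$ give {\bf (H2)}.

\smallskip\noindent
(ii) {\it The mean square of the zeta function}. For $R=E$ take $\lambda=\pi/2$, $c_n=e(-1/8)(-1)^nd(n)$ and $\kappa=1/6$. Hypothesis {\bf (H3)} is checked in Lemma \ref{atk}.

\smallskip\noindent
(iii) {\it Cusp forms}. Let $a(n)$ be the coefficients of a normalized cuspidal Hecke eigenform of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$, and let $R(x)=x^{(1-k)/2}\sum_{n\le x}a(n)$. Take $\lambda=1/4$, $\kappa=0$ and $c_n=e(-1/8)a(n)n^{(1-k)/2}/(2\pi)$. The three hypotheses follow from Deligne's bound, Rankin's formula $\sum_{p\le x}a(p)^2p^{1-k}\log p\sim x$ \cite{ran}, and the truncated formula in \cite[Theorem 1.1]{jut87}.

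\medskip
Let $\theta_q$ be independent and uniform on $\mathbb R/\mathbb Z$, and define
\begin{equation}\label{defY}
f_q(\theta)=\re\sum_{k\ge1}\frac{c_{qk^2}}{(qk^2)^{3/4}}\,e(k\theta),\qquad Y(u)=\sum_qf_q(\theta_q+u\sqrt q).
\end{equation}
For each $u$ the second series converges in $L^2$. Let $\xi_X$ be uniform on $[X,2X]$ and set $\tau_X=\sqrt{\xi_X/\lambda}$. The distance from $x$ to the next zero or sign change of $R$ is
\[
G(x)=\inf\{y\ge0:\ R(x)R(x+y)\le0\}.
\]
We can now state our main result.

\begin{theorem}\label{thm1}
Assume {\bf (H1)}--{\bf (H3)}.
\begin{itemize}
\item[(a)] The process $Y$ has a continuous version and, as $X\to\infty$,
\[
\big(F(\tau_X+u),\ u\ge0\big)\law\big(Y(u),\ u\ge0\big)
\]
in the Skorokhod space $D([0,\infty))$.
\item[(b)] The numbers $p_\pm=\PP(\pm Y(0)>0)$ are positive and $p_++p_-=1$. For every $\ve>0$ there is an $\eta>0$ such that, for large $X$ and either sign, the set
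\[
\big\{x\in[X,2X]:\ \pm R(y)>\eta X^{1/4}\ \text{ for all }y\in[x,x+\eta\sqrt X]\big\}
\]
has measure at least $(p_\pm-\ve)X$.
\item[(c)] The first zero $\Gamma=\inf\{u\ge0:Y(u)=0\}$ lies in $(0,\infty)$ almost surely, and
\[
G(\xi_X)/\sqrt{\xi_X}\law2\sqrt\lambda\;\Gamma .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For each of $\Delta$, $P$ and $E$, the longest subinterval of $[X,2X]$ on which the function is positive has length $\asymp\sqrt X$, and there are $\gg\sqrt X$ disjoint such intervals of length $\gg\sqrt X$. The same holds for negative values. If $x_1<x_2<\cdots$ are the zeros of $E$ in $[1,\infty)$, then for every $\alpha>1$,
\[
\sum_{x_n\le X}(x_{n+1}-x_n)^\alpha\sim\frac{2\alpha}{\alpha+1}\,(2\pi)^{\frac{\alpha-1}2}\,\EE\big[\Gamma^{\alpha-1}\big]\,X^{\frac{\alpha+1}2}.
\]
\end{corollary}

Our second theorem concerns small values. Tsang \cite{tsang} asked whether there exist $\beta>1/4$, $\delta>0$ and arbitrarily large $x$ such that
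\[
\int_x^{x+x^\beta}|\Delta(y)|\,dy\ll x^{\beta+1/4-\delta}.
\]
Ivi\'c and Zhai \cite[Section 7]{iz} observe that this is easy for $\beta<1/4$ and false for $1/2<\beta<1$. They propose two approaches to the remaining range, but leave it open. The answer is affirmative for every $\beta<1/2$, even in the supremum norm. We do not treat the endpoint $\beta=1/2$.

\begin{theorem}\label{thm2}
Assume {\bf (H1)}--{\bf (H3)}. Let $0<\beta<1/2$ and $\delta=(1-2\beta)/2400$. For large $X$ there are $\gg\sqrt X$ disjoint intervals $[x,x+x^\beta]\subset[X,2X]$ throughout which $R(y)\ll X^{1/4-\delta}$.
\end{theorem}

Hypotheses {\bf (H1)} and {\bf (H3)} are used to show that a short partial sum of the series approximates $F$ \emph{uniformly} on most unit intervals (Proposition \ref{unif}). Hypothesis {\bf (H2)} prevents $Y$ from touching zero without crossing it. We have not optimized any numerical exponent.

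The difficulty is to rule out narrow spikes of $F$. A dyadic block $N<n\le2N$ of the series produces a spike of height $1$ when a sum $\sum a_ne(t\sqrt n)$ with essentially bounded coefficients reaches the size $N^{3/4}$. At this size the mean value theorem allows a spike in every unit interval. The fourth moment bound of Robert and Sargos \cite{rs} does better for $N\le T^{1-\ve}$, but the truncated expansion requires blocks with $N>T$. Proposition \ref{lv} saves a power of $N$ in the whole range that we need.

The proof in \cite{hbt} combines Jutila's mean square estimate for increments \cite{jut84} with a dyadic chaining, and both ingredients contribute logarithms. That method was carried over to short ranges in \cite{iz}, with the same factor $(\log X)^{-5}$, and conditionally to the Piltz divisor problem in \cite{bc}. We know of no earlier removal of the logarithmic factor. The limit law of $F(\tau_X)$ at a single point, together with the series \eqref{defY} at $u=0$, is due to Heath-Brown \cite{hb92}. See \cite{bcdl} for shifted circles and \cite{lam} for a rate of convergence.

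For Dirichlet polynomials, the barrier at $N^{3/4}$ was passed by Guth and Maynard \cite{gm}. Their theorem concerns the frequencies $\log n$ and does not cover our sums. We follow their way of bounding the additive energy of a set of large values, which builds on Heath-Brown \cite{hb79}, and apply it to sextuples. In place of their trace computation we use the fact that, for the frequencies $\sqrt n$, Poisson summation produces a quadratic phase. The resulting bilinear form is bounded by additive energy, as in the double large sieve \cite{bi} and in the uncertainty principle of \cite{dz}.

Section 2 contains preliminary facts. The large values estimate and the uniform approximation are obtained in Section 3, and the results above are proved in Section 4. Implied constants may depend on $R$ and on fixed parameters such as $\ve$ or $\beta$, but never on $X$, $T$, $Q$ or $N$.

\section{Preliminaries}

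We begin with the verification of {\bf (H3)} for $E$. Truncating Atkinson's formula by averaging is a standard device, see \cite[Chapter 15]{ivbook}.

\begin{lemma}\label{atk}
The function $E$ satisfies {\bf (H3)} with $\lambda=\pi/2$, $c_n=e(-1/8)(-1)^nd(n)$ and $\kappa=1/6$.
\end{lemma}

\begin{proof}
For $y\asymp T^2$, Atkinson's formula \cite{atk} states that
\begin{align*}
E(y)&=\Big(\frac{2y}\pi\Big)^{1/4}\sum_{n\le T^2}\frac{(-1)^nd(n)}{n^{3/4}}\,\frac{z(1+z^2)^{-1/4}}{\arsinh z}\cos\psi(y,n)\\
&\quad-2\sum_{n\le N'(y)}\frac{d(n)}{\sqrt n\,\log(y/2\pi n)}\cos\Big(y\log\frac y{2\pi n}-y+\frac\pi4\Big)+O(\log^2T),
\end{align*}
where $z=\sqrt{\pi n/2y}$ and
\[
\psi(y,n)=2y\big(\arsinh z+z\sqrt{1+z^2}\big)-\frac\pi4,\qquad
N'(y)=\frac y{2\pi}+\frac{T^2}2-\Big(\frac{T^4}4+\frac{T^2y}{2\pi}\Big)^{1/2}.
\]
Let $t\in[T,2T]$, $x=\pi t^2/2$ and $H=T^{1/2-1/200}$. Fix a smooth probability density $\varphi$ supported in $[0,1]$ and put $E_\pm=\int E(x\pm Hv)\varphi(v)\,dv$. Since $|\zeta|^2\ge0$,
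\begin{equation}\label{sand}
E_--O(H\log T)\le E(x)\le E_++O(H\log T).
\end{equation}

Insert Atkinson's formula in $E_\pm$, with $y=x\pm Hv$. Replacing $N'(y)$ by $N'(x)$ changes $O(H)$ terms of size $O(T^{-1+\ve})$, which costs $O(1)$. In the second sum, the $v$-derivative of the phase has modulus $H\log(y/2\pi n)\gg H$. In the first sum it has modulus $2H\arsinh z$, which is $\gg T^{1/800}$ when $n>T^{81/80}$. In both sums the higher $v$-derivatives of the phase are $O(1)$, and all $v$-derivatives of the amplitude are $O(T)$. By repeated integration by parts, these two groups of terms contribute $O(1)$.

For the remaining terms write $y=\pi t'^2/2$, so that $|t'-t|\le T^{-1/2}$ and $z=\sqrt n/t'$. Then
\[
\frac{z(1+z^2)^{-1/4}}{\arsinh z}=1+O\Big(\frac n{T^2}\Big),\qquad
\frac{\psi(y,n)}{2\pi}=t'\sqrt n+\frac{n^{3/2}}{6t'}-\frac18+O\Big(\frac{n^{5/2}}{T^3}\Big).
\]
Hence these terms add up to $t^{1/2}\big(\Sigma_T(t')+O(T^{-1/5})\big)$. By \eqref{sand}, up to an error $O(T^{-1/250})$, the number $F(t)$ lies between the minimum and the maximum of $\Sigma_T$ on $[t-T^{-1/2},t+T^{-1/2}]$. The intermediate value theorem finishes the proof.
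\end{proof}

For $Q\ge1$ we introduce the partial sums
\[
F_Q(t)=\re\sum_{n\le Q}\frac{c_n}{n^{3/4}}\,e(t\sqrt n),\qquad
Y_Q(u)=\re\sum_{qk^2\le Q}\frac{c_{qk^2}}{(qk^2)^{3/4}}\,e\big(k(\theta_q+u\sqrt q)\big).
\]
Whenever $X$ and $T$ appear together, they are related by $T=\sqrt{X/\lambda}$. Thus $\tau_X$ has density $2t/T^2$ on $[T,\sqrt2\,T]$.

\begin{lemma}\label{weyl}
For fixed $Q$ and $Q'$, the pair $\big(F_Q(\tau_X+\cdot),F_{Q'}(\tau_X+\cdot)\big)$ converges in law to $(Y_Q,Y_{Q'})$ in $C([0,\infty))^2$ as $X\to\infty$.
\end{lemma}

\begin{proof}
We have $\EE\,e(a\tau_X)\to0$ for every real $a\ne0$, and the numbers $\sqrt q$ are linearly independent over $\mathbb Q$ \cite{bes}. By Weyl's criterion, any finite family of the variables $\tau_X\sqrt q$ converges modulo $1$ to the corresponding $\theta_q$. The two partial sums are continuous functions of such a family.
\end{proof}

We will use two more elementary facts. If $\Phi$ is a $C^1$ function on an interval $I$ with $1/K\le|I|\le2/K$, then $\sup_I|\Phi|\le K\int_I|\Phi|+\int_I|\Phi'|$. By H\"older's inequality, for fixed $p\ge1$,
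\begin{equation}\label{sob}
\sup_I|\Phi|^p\ll K\int_I\big(|\Phi|^p+|\Phi'/K|^p\big).
\end{equation}
Next, {\bf (H1)} and the bound $|e(kv)-1|\ll(k|v|)^{1/3}$ give, for $0<\ve<1/12$,
\begin{equation}\label{fq}
f_q(\theta)\ll q^{-3/4+\ve},\qquad f_q(\theta+v)-f_q(\theta)\ll q^{-3/4+\ve}|v|^{1/3}.
\end{equation}

\section{Large values and uniform approximation}

Let $N$ be large, $K=\sqrt N$, $1\le M,\Lambda\le N^{1/8}$ and $Z\ge1$. Consider
\[
g(x)=x^{1/2}+\omega x^{3/2},\qquad S(s)=\sum_{N<n\le2N}a_n\,e(sg(n)),
\]
where $|a_n|\le1$ and the real number $\omega$ satisfies
\begin{equation}\label{omega}
|\omega|MN^2\le\Lambda.
\end{equation}
In particular $|\omega|N\le N^{-7/8}$. The perturbation is needed only when $\kappa\ne0$, and for $\Delta$ and $P$ one may take $\omega=0$, $\Lambda=1$.

\begin{proposition}\label{lv}
Let $W\subset[0,KM]$ be a $1$-separated set on which $|S|\ge N^{3/4}/Z$. Then, with an absolute implied constant,
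\[
|W|\ll Z^{10/3}KM^{2/3}\Lambda^{1/6}+Z^{12}M^5\Lambda .
\]
\end{proposition}

The proof occupies the next two subsections. Put $L=|W|$ and $V=N^{3/4}/Z$. Clearly $L\le2KM$. We may assume that $L\ge Z^2K$, since otherwise there is nothing to prove.

\subsection{Upper bound for the additive energy}

For $j=1,2,3$ and $\mathbf s\in W^{2j}$, set
\[
\sigma(\mathbf s)=s_1+\dots+s_j-s_{j+1}-\dots-s_{2j},\qquad
\cE_j=\#\{\mathbf s\in W^{2j}:|\sigma(\mathbf s)|\le1/K\}.
\]
Thus $\cE_1=L$. Let $\nu_l$ count the $j$-tuples whose sum lies in $[l/K,(l+1)/K)$. Then $\sum_l\nu_l^2\le\cE_j$. Using $2\nu_l\nu_{l'}\le\nu_l^2+\nu_{l'}^2$, we get for every $A\ge1$
\begin{equation}\label{coarse}
\sum_{\mathbf s\in W^{2j}}\Big(1+\frac{K|\sigma(\mathbf s)|}A\Big)^{-2}\ll\sum_{l,l'}\nu_l\nu_{l'}\Big(1+\frac{|l-l'|}A\Big)^{-2}\ll A\,\cE_j .
\end{equation}

\begin{lemma}\label{energy}
We have $\cE_3\ll Z^8N^2L+ML^6/N$.
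\end{lemma}

\begin{proof}
Put $\widehat W(v)=\sum_{s\in W}e(sv)$ and $\cD_j=\cE_j+ML^{2j}/N$.

\step1 We first bound the even moments of $\widehat W$ on the differences of the frequencies. Let $D(\sigma)=\sum_{N<n\le2N}e(\sigma g(n))$. On $[N,2N]$ we have $0<g'\le1/K$, $g'\gg1/K$ and $-g''\asymp K^{-3}$. For $|\sigma|\le K/2$, the Kusmin--Landau inequality gives $D(\sigma)\ll\min(N,K/|\sigma|)$. For $K/2<|\sigma|\le3KM$, van der Corput's second derivative test gives
\[
D(\sigma)\ll N(|\sigma|/K^3)^{1/2}+(K^3/|\sigma|)^{1/2}\ll(NM)^{1/2}.
\]
Both tests can be found in \cite[Theorems 2.1 and 2.2]{gk}. So $|D(\sigma)|^2\ll N^2(1+K|\sigma|)^{-2}+NM$ for $|\sigma|\le3KM$. By \eqref{coarse}, for $j=1,2,3$,
\begin{equation}\label{even}
\sum_{N<n,n'\le2N}\big|\widehat W(g(n)-g(n'))\big|^{2j}=\sum_{\mathbf s\in W^{2j}}|D(\sigma(\mathbf s))|^2\ll N^2\cD_j .
\end{equation}

\step2 Let $j\in\{2,3\}$. In a tuple counted by $\cE_j$, the point $s_{2j}$ lies within $1/K$ of
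\[
\varrho=s_1+\dots+s_j-s_{j+1}-\dots-s_{2j-1},
\]
and it is determined by the other coordinates. Since $|S(s_{2j})|\ge V$, inequality \eqref{sob} yields
\[
V^2\cE_j\ll\sup_{|v|\le1/K}\ \sum_{s_1,\dots,s_{2j-1}\in W}\big(|S(\varrho+v)|^2+|S'(\varrho+v)/K|^2\big).
\]
Both $S$ and $S'/K$ have bounded coefficients. Expand the squares, sum over the $s_i$, and then apply the Cauchy--Schwarz inequality and \eqref{even}. This gives
\[
V^2\cE_j\ll\sum_{N<n,n'\le2N}\big|\widehat W(g(n)-g(n'))\big|^{2j-1}\ll N^2(\cD_{j-1}\cD_j)^{1/2}.
\]
As $N^2/V^2=Z^2K$, we obtain $\cD_j\ll Z^2K(\cD_{j-1}\cD_j)^{1/2}+ML^{2j}/N$, and therefore
\[
\cD_j\ll Z^4N\cD_{j-1}+ML^{2j}/N .
\]
Starting from $\cD_1=L+ML^2/N$, we find
\[
\cD_3\ll Z^8N^2L+\frac MN\big(Z^8N^2L^2+Z^4NL^4+L^6\big).
\]
The lemma follows because $Z^4N\le L^2$.
\end{proof}

\subsection{Poisson summation and a sixth moment}

The next lemma goes in the opposite direction: it forces a large set $W$ to have large energy.

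\begin{lemma}\label{dual}
We have $L^2K/Z^2\ll NL+L^{5/6}K^{4/3}M^{2/3}(\Lambda\cE_3)^{1/6}$.
\end{lemma}

\begin{proof}
Choose $\epsilon_s$ of modulus $1$ with $\epsilon_sS(s)=|S(s)|$. Fix a smooth $w\ge0$, supported in $[1/2,2]$ and equal to $1$ on $[1,\sqrt2]$.

\step1 We start as in the Hal\'asz--Montgomery method. By the Cauchy--Schwarz inequality and Poisson summation,
\begin{equation}\label{hm}
L^2V^2\le\Big|\sum_{s\in W}\epsilon_sS(s)\Big|^2\ll N\sum_{n\ge1}w\Big(\frac{\sqrt n}K\Big)\Big|\sum_{s\in W}\epsilon_se(sg(n))\Big|^2=N\sum_{m\in\mathbb Z}I_m ,
\end{equation}
where $I_m=\sum_{s,s'}\epsilon_s\overline{\epsilon_{s'}}\,k_m(s-s')$ and
\[
k_m(u)=\int_0^\infty w\Big(\frac{\sqrt x}K\Big)e(ug(x)-mx)\,dx=2N\int zw(z)\,e\big(Ku(z+\omega Nz^3)-mNz^2\big)\,dz.
\]
Only $|u|\le KM$ occurs, and $I_{-m}=\overline{I_m}$.

Two integrations by parts give $k_0(u)\ll N(1+K|u|)^{-2}$, so $I_0\ll NL$. If $m>2M$, then $|Ku|\le mN/2$. On the support of $w$, the derivative of the phase then has modulus at least $mN/3$, and the higher derivatives are $O(mN)$. Thus $k_m(u)\ll m^{-2}N^{-1}$ and $\sum_{m>2M}|I_m|\ll L^2/N\ll L$.

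\step2 Let $1\le m\le2M$. We evaluate $k_m$, treating the perturbation as part of the amplitude:
\[
k_m(u)=\int A_u(y)\,e(uy-my^2)\,dy,\qquad A_u(y)=2y\,w(y/K)\,e(\omega uy^3).
\]
By \eqref{omega} we have $|\omega u|K^3\le\Lambda$, so $A_u^{(j)}\ll_jK(\Lambda/K)^j$. Hence the Fourier transform satisfies $\widehat{A_u}(v)\ll N(1+K|v|/\Lambda)^{-4}$, and
\[
\int v^2|\widehat{A_u}(v)|\,dv\ll\Lambda^3/K\le1 .
\]
Write $A_u(y)=\int\widehat{A_u}(v)e(vy)\,dv$. Fresnel's integral and the estimate $e(v^2/4m)=1+O(v^2)$ give
\[
k_m(u)=\frac{e(-1/8)}{\sqrt{2m}}\int\widehat{A_u}(v)\,e\Big(\frac{(u+v)^2}{4m}\Big)dv
=\frac{e(-1/8)}{\sqrt{2m}}\,e\Big(\frac{u^2}{4m}\Big)b(u)+O(1),
\]
where
\[
b(u)=A_u\Big(\frac u{2m}\Big)=\frac um\,w\Big(\frac u{2mK}\Big)e\Big(\frac{\omega u^4}{8m^3}\Big).
\]
We regard $b$ as a function on the whole line. Since $|\omega|mK^4\le2\Lambda$,
\begin{equation}\label{amp}
\operatorname{supp}b\subset[mK,4mK],\qquad b^{(j)}\ll_jK\Big(\frac\Lambda{mK}\Big)^j\quad(j\ge0).
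\end{equation}
Define
\[
\Phi_b(y)=\sum_{s'\in W}\overline{\epsilon_{s'}}\,e\Big(\frac{(y-s')^2}{4m}\Big)b(y-s').
\]
By H\"older's inequality,
\begin{equation}\label{Im}
I_m\ll m^{-1/2}L^{5/6}\Big(\sum_{s\in W}|\Phi_b(s)|^6\Big)^{1/6}+L^2 .
\end{equation}

\step3 We now estimate the sixth moment, using only \eqref{amp}. When $|\Phi_b(y)|^6$ is expanded, the terms in $y^2$ cancel in the phase. Therefore
\[
\int|\Phi_b|^6\le\sum_{\mathbf s\in W^6}\bigg|\int e\Big(-\frac{y\,\sigma(\mathbf s)}{2m}\Big)\prod_{i=1}^3b(y-s_i)\prod_{i=4}^6\overline{b(y-s_i)}\,dy\bigg|.
\]
The product of the six factors is supported in an interval of length $3mK$. It is $O(K^6)$, and its second derivative is $O(K^6(\Lambda/mK)^2)$. Estimating trivially, or integrating by parts twice, we see that each integral is $O\big(mK^7(1+K|\sigma(\mathbf s)|/\Lambda)^{-2}\big)$. By \eqref{coarse},
\[
\int|\Phi_b|^6\ll mK^7\Lambda\cE_3 .
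\]
Moreover $\Phi_b'/K=\Phi_{b_1}$, where $b_1(u)=K^{-1}\big(\pi iu\,b(u)/m+b'(u)\big)$ also satisfies \eqref{amp}. Applying \eqref{sob} on the disjoint intervals $[s,s+1/K]$, we get
\[
\sum_{s\in W}|\Phi_b(s)|^6\ll mK^8\Lambda\cE_3 .
\]
Insert this in \eqref{Im} and sum over $m$:
\[
\sum_{1\le m\le2M}|I_m|\ll L^{5/6}K^{4/3}M^{2/3}(\Lambda\cE_3)^{1/6}+ML^2 .
\]
Since $ML\le2KM^2\le N$ and $V^2/N=K/Z^2$, the lemma follows from \eqref{hm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lv}]
Lemma \ref{energy} gives $\cE_3^{1/6}\ll Z^{4/3}K^{2/3}L^{1/6}+M^{1/6}K^{-1/3}L$. By Lemma \ref{dual},
\[
L\ll Z^2K+Z^{10/3}KM^{2/3}\Lambda^{1/6}+Z^2M^{5/6}\Lambda^{1/6}L^{5/6}.
\]
The first term is at most the second. If the third term is the largest, then $L\ll Z^{12}M^5\Lambda$.
\end{proof}

\subsection{Uniform approximation on unit intervals}

We apply Proposition \ref{lv} on short windows and add up the results, as in Huxley's subdivision argument \cite{hux}.

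\begin{proposition}\label{unif}
Assume {\bf (H1)} and {\bf (H3)}. There is a constant $C$ such that, for large $T$ and $1\le Q\le T^{1/2}$, all but $O(TQ^{-1/400})$ integers $l\in[T,2T]$ satisfy
\[
\sup_{l\le t\le l+1}|F(t)-F_Q(t)|\le CQ^{-1/600}.
\]
\end{proposition}

\begin{proof}
We may assume that $Q$ is large. For $N=2^jQ<T^{81/80}$ with $j\ge0$, let
\[
S_N(t)=\sum_{N<n\le\min(2N,T^{81/80})}\frac{c_n}{n^{3/4}}\,e\Big(t\sqrt n+\frac{\kappa n^{3/2}}t\Big),\qquad
\mathcal B_N=\big\{t\in[T/2,3T]:|S_N(t)|>2N^{-1/600}\big\}.
\]

\step1 We show that $\mathcal B_N$ meets $O(TN^{-1/400})$ of the intervals $[l,l+1]$. Take
\[
K=N^{1/2},\qquad M=N^{1/12},\qquad\Lambda=N^{1/9},\qquad Z=N^{1/500}.
\]
Cover $[T/2,3T]$ by $O(T/KM)$ windows $[t_0,t_0+KM]$ with $t_0\ge T/2$. Fix a window and put $\omega=-\kappa/t_0^2$. Since $T\ge N^{80/81}$, we have $|\omega|MN^2\ll N^{35/324}=o(\Lambda)$, so \eqref{omega} holds. For $0\le s\le KM$ and $n\le2N$,
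\[
(t_0+s)\sqrt n+\frac{\kappa n^{3/2}}{t_0+s}=t_0\sqrt n+\frac{\kappa n^{3/2}}{t_0}+sg(n)+O(N^{8/3}T^{-3}),
\]
and the error is $O(N^{-8/27})$. By {\bf (H1)}, there are coefficients $|a_n|\le1$ for which
\[
S_N(t_0+s)=N^{-3/4+1/3000}\big(S(s)+O(N^{19/27})\big).
\]
Now $\frac1{600}+\frac1{3000}=\frac1{500}$ and $\frac{19}{27}<\frac34-\frac1{500}$. Hence $t_0+s\in\mathcal B_N$ implies $|S(s)|\ge N^{3/4}/Z$. By Proposition \ref{lv}, a $1$-separated subset of $\mathcal B_N$ inside the window has cardinality
\[
\ll KM\big(N^{\frac1{150}-\frac1{108}}+N^{\frac3{125}-\frac1{18}}\big)\ll KMN^{-1/400}.
\]
Taking a maximal such subset in each window proves the claim.

\step2 Discard every $l$ for which $l+1>2T$ or $[l-1,l+2]$ meets some $\mathcal B_N$. Summing over $N=2^jQ$, we see that $O(TQ^{-1/400})$ integers are discarded. Let $l$ be one of the others, let $t\in[l,l+1]$, and take $t'$ from {\bf (H3)}. The terms of $\Sigma_T(t')$ with $n>Q$ contribute at most $\sum_N2N^{-1/600}\ll Q^{-1/600}$. The sum of those with $n\le Q$ differs from $F_Q(t)$ by
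\[
O\big(Q^{3/4+\ve}T^{-1/2}+Q^{7/4+\ve}T^{-1}\big)=O(T^{-1/9}).
\]
Both this error and the one in {\bf (H3)} are $O(Q^{-1/600})$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We first deduce the functional convergence from Proposition \ref{unif}. Then we show that the extrema of $Y$ over an interval are almost surely nonzero, which allows us to pass to the limit in the first sign change. Write $\|\cdot\|_A$ for the supremum norm on $[0,A]$.

\begin{proposition}\label{fclt}
Part (a) of Theorem \ref{thm1} holds. Moreover, for every $h>0$, the infimum and the supremum of $F(\tau_X+\cdot)$ on $[0,h]$ converge jointly in law to those of $Y$.
\end{proposition}

\begin{proof}
The density of $\tau_X$ is at most $3/T$. So Proposition \ref{unif} gives, for fixed $A$, large $X$ and $1\le Q\le T^{1/2}$,
\begin{equation}\label{prob}
\PP\big(\|(F-F_Q)(\tau_X+\cdot)\|_A>CQ^{-1/600}\big)\ll_AQ^{-1/400}.
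\end{equation}
Use this for fixed $Q\le Q'$ and let $X\to\infty$. By Lemma \ref{weyl} and the portmanteau theorem,
\[
\PP\big(\|Y_Q-Y_{Q'}\|_A>2CQ^{-1/600}\big)\ll_AQ^{-1/400}.
\]
Thus $Y_Q$ converges in probability, uniformly on compact intervals, to a continuous process. This process is a version of $Y$, because $Y_Q(u)\to Y(u)$ in $L^2$ by orthogonality. Both assertions now follow from \eqref{prob}, Lemma \ref{weyl} and \cite[Theorem 3.2]{bil}, on letting first $X\to\infty$ and then $Q\to\infty$.
\end{proof}

From now on $Y$ is the continuous version. Put
\[
B_Q(u)=\sum_{Q<q\le2Q}f_q(\theta_q+u\sqrt q).
\]
The process $Y-B_Q$ is continuous and independent of $B_Q$. The next lemma adapts Erd\H os's antichain proof of the Littlewood--Offord inequality \cite{erd}.

\begin{lemma}\label{anti}
For large $Q$, uniformly in $0\le h\le Q^{-0.55}$ and in continuous $\varphi:[0,h]\to\mathbb R$,
\[
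\PP\Big(\big|\min_{[0,h]}(\varphi+B_Q)\big|\le\tfrac13Q^{-0.76}\Big)\ll Q^{-0.49}.
\]
\end{lemma}

\begin{proof}
Let $\ve=1/200$ and $\rho=Q^{-3/4-2\ve}=Q^{-0.76}$. By {\bf (H1)} and {\bf (H2)}, the set $\mathcal Q$ of $q\in(Q,2Q]$ with $|c_q|\ge Q^{-\ve}$ has at least $Q^{1-\ve}$ elements.

Let $q\in\mathcal Q$. The function $f_q$ has mean zero, and its first Fourier coefficient has modulus $\frac12|c_q|q^{-3/4}$. So its positive and negative parts both have integral $\gg Q^{-3/4-\ve}$. By \eqref{fq}, each of the sets $\{\pm f_q\ge\rho\}$ has measure $\gg Q^{-2\ve}$. Choose subsets $A_q^\pm$ of them with measure exactly $Q^{-3\ve}$. For $u\in[0,h]$ we have $u\sqrt q\ll Q^{-10\ve}$, and by \eqref{fq} a shift by $u\sqrt q$ changes $f_q$ by $O(\rho Q^{-\ve/3})$. Therefore
\begin{equation}\label{switch}
\pm f_q(\theta+u\sqrt q)\ge\rho/2\qquad\text{for }\theta\in A_q^\pm,\ u\in[0,h].
\end{equation}

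We generate the variables $\theta_q$, $q\in\mathcal Q$, from independent choices as follows. Declare $q$ active with probability $2Q^{-3\ve}$. If $q$ is active, pick one uniform point in each of $A_q^+$ and $A_q^-$, and let a fair sign decide which of the two is $\theta_q$. Otherwise take $\theta_q$ uniform outside $A_q^+\cup A_q^-$. The number $J$ of active indices is binomial with mean at least $2Q^{1-4\ve}$. By Chebyshev's inequality, $\PP(J<Q^{1-4\ve})\ll Q^{-1+4\ve}$.

Condition on everything except the $J$ signs. By \eqref{switch}, changing one sign from $-$ to $+$ raises $\min_{[0,h]}(\varphi+B_Q)$ by at least $\rho$. So the sign vectors for which this minimum lies in $[-\rho/3,\rho/3]$ form an antichain. By Sperner's theorem they have probability at most $2^{-J}\binom J{\lfloor J/2\rfloor}$. For $J\ge Q^{1-4\ve}$ this is $O(Q^{-1/2+2\ve})$, as required.
\end{proof}

\begin{proposition}\label{touch}
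For every $h\ge0$ we have $\PP(\min_{[0,h]}Y=0)=\PP(\max_{[0,h]}Y=0)=0$.
\end{proposition}

\begin{proof}
Since $-R$ also satisfies the hypotheses, it is enough to consider $p(h)=\PP(\min_{[0,h]}Y=0)$. Lemma \ref{anti} with $\varphi=Y-B_Q$ gives $p(0)=0$.

\step1 We claim that $\PP(\|B_Q\|_1>Q^{-1/5})\ll Q^{-1}$. For fixed $u$, the variable $B_Q(u)$ is a sum of $O(Q)$ independent centered terms, each $O(Q^{-0.745})$ by \eqref{fq}. Hoeffding's inequality gives $\PP(|B_Q(u)|>\frac12Q^{-1/5})\le2\exp(-cQ^{0.09})$ for some $c>0$. Again by \eqref{fq}, $B_Q$ varies by $O(Q^{-1/2})$ on intervals of length $Q^{-3}$. A union bound over a grid of this mesh proves the claim.

\step2 We show that $p(h)=o(h)$ as $h\to0$, by using Lemma \ref{anti} at two scales. Define $Q$ by $h=Q^{-0.55}$, and put $Q_1=Q^{1/4}$ and $\mu=\min_{[0,h]}(Y-B_Q)$. By Step 1,
\[
p(h)\le\PP\Big(\min_{[0,h]}Y=0,\ |\mu|\le Q^{-1/5}\Big)+O(Q^{-1}).
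\]
Condition on $Y-B_Q$ and apply Lemma \ref{anti}. This gives
\[
p(h)\ll Q^{-0.49}\,\PP(|\mu|\le Q^{-1/5})+Q^{-1}.
\]
For large $Q$ we have $Q^{-1/5}\le\frac13Q_1^{-0.76}$, $h\le Q_1^{-0.55}$ and $2Q_1<Q$. Conditioning on $Y-B_Q-B_{Q_1}$ and applying the lemma with $Q_1$, we get $\PP(|\mu|\le Q^{-1/5})\ll Q_1^{-0.49}$. Hence $p(h)\ll Q^{-0.61}=o(h)$.

\step3 The process $Y$ is stationary. Dividing $[0,h]$ into $n$ equal parts gives $p(h)\le np(h/n)$, and the right-hand side tends to $0$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (a) is contained in Proposition \ref{fclt}.

The variable $Y(0)$ is centered, and it is almost surely nonzero by Proposition \ref{touch}. Hence $p_\pm>0$ and $p_++p_-=1$. By continuity of $Y$, there is an $h>0$ such that $\PP(\min_{[0,h]}(\pm Y)>h)>p_\pm-\ve$ for both signs. By Proposition \ref{fclt}, for large $X$,
\[
\PP\Big(\inf_{0\le u\le h}\pm F(\tau_X+u)>h\Big)>p_\pm-\ve .
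\]
On this event $\pm R(y)>hT^{1/2}$ for all $y\in[\xi_X,\xi_X+2\lambda Th]$. This proves (b) with $\eta=h\min(\lambda^{-1/4},2\lambda^{1/2})$.

We turn to (c). Since $Y(0)\ne0$, we have $\Gamma>0$. The flow $(\theta_q)\mapsto(\theta_q+u\sqrt q)$ is ergodic, because the $\sqrt q$ are linearly independent over $\mathbb Q$. So $Y$ almost surely takes both signs on $[0,\infty)$, and $\Gamma<\infty$. Let
\[
\Gamma_X=\inf\{u\ge0:F(\tau_X)F(\tau_X+u)\le0\}.
\]
Fix $h>0$. Let $\Pi_X$ be the product of the infimum and the supremum of $F(\tau_X+\cdot)$ on $[0,h]$, and let $\Pi$ be the same product for $Y$. By right-continuity of $F$,
\[
\{\Pi_X>0\}\subset\{\Gamma_X>h\}\subset\{\Pi_X\ge0\}.
\]
Proposition \ref{fclt} gives $\Pi_X\law\Pi$, and Proposition \ref{touch} gives $\PP(\Pi=0)=0$. It follows that $\PP(\Gamma_X>h)\to\PP(\Pi>0)=\PP(\Gamma>h)$. Thus $\Gamma_X\law\Gamma$, and (c) follows from the identity $G(\xi_X)=2\sqrt{\lambda\xi_X}\,\Gamma_X+\lambda\Gamma_X^2$.
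\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\ve=\frac12\min(p_+,p_-)$ in Theorem \ref{thm1}(b). Each of the two sets there has measure $\gg X$, so it contains $\gg\sqrt X$ points at mutual distances greater than $\eta\sqrt X$. Together with \eqref{tong}, this proves the assertions on intervals.

The function $E$ is real analytic on $(0,\infty)$, so its zeros are isolated, and $G(x)=x_{n+1}-x$ on $(x_n,x_{n+1})$. By \eqref{tong} we have $G(x)\ll\sqrt x$. Hence
\[
\sum_{x_n\le X}(x_{n+1}-x_n)^\alpha=\alpha\int_1^XG(x)^{\alpha-1}dx+O(X^{\alpha/2}).
\]
As $G(x)/\sqrt x$ is bounded, Theorem \ref{thm1}(c) shows that the mean of $(G(x)/\sqrt x)^{\alpha-1}$ over $[X,2X]$ tends to $(2\pi)^{(\alpha-1)/2}\,\EE[\Gamma^{\alpha-1}]$. By dyadic decomposition, the mean over $[1,X]$ has the same limit. An integration by parts gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
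Let $Q=T^{1/2-\beta}$ and choose $A$ with $\PP(\Gamma<A)>3/4$. By \eqref{prob} and the convergence of $\Gamma_X$, for large $X$ the point $t=\tau_X$ has the following three properties with probability at least $1/2$:
\[
t+A+1\le\sqrt2\,T,\qquad\|(F-F_Q)(t+\cdot)\|_{A+1}\le CQ^{-1/600},\qquad F(t)F(t+u)\le0\ \text{ for some }u\in[0,A].
\]
The density of $\tau_X$ is at most $3/T$. So we can select $\gg T$ such points $t$ for which the intervals $[t,t+A+1]$ are disjoint.

Fix one of them. Since $F_Q$ is continuous, the last two properties provide a $t_0\in[t,t+A]$ with $|F_Q(t_0)|\le CQ^{-1/600}$. Put $x=\lambda t_0^2$. If $y=\lambda t_1^2\in[x,x+x^\beta]$ with $t_1>0$, then $0\le t_1-t_0\ll T^{2\beta-1}=Q^{-2}$. In particular $t_1\in[t,t+A+1]$. By {\bf (H1)} we have $F_Q'\ll Q$, and therefore
\[
|R(y)|=t_1^{1/2}|F(t_1)|\ll T^{1/2}\big(Q^{-1/600}+Q^{-1}\big)\ll X^{1/4-(1-2\beta)/2400}.
\]
The intervals $[x,x+x^\beta]$ obtained in this way are disjoint and lie in $[X,2X]$.
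\end{proof}

\end{document}
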